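# Multiplicative functions on sums of a square, a cube and a sixth power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Chowla's conjecture for the polynomials $ax^2+by^3+cz^6+d$: the Liouville function has mean value zero on their values. The method applies to all multiplicative functions of modulus at most one, and it also shows that the largest prime factor of these values follows Dickman's law. All the results are unconditional.

## 1. Introduction and statement of results

Chowla's conjecture [Ch], in its general form, predicts that the Liouville function $\lambda$ has mean value zero on the values of any integer polynomial which is not a constant multiple of a square. Because of the parity problem, sieve information alone cannot give this, and the conjecture is known in few cases.

Most of the known cases in few variables rest on a factorization of the polynomial. Helfgott [He1, He2, He3] treated binary cubic forms and $x^2+y^4$, building on work of Heath-Brown [HB1] and of Friedlander and Iwaniec [FI]. Products of linear forms in several variables are covered by the work of Green, Tao and Ziegler [GT, GTZ], and Frantzikinakis and Host [FH] allowed an additional quadratic factor of a certain type.

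For a diagonal polynomial $\sum_i a_ix_i^{k_i}$ one can try the circle method instead, provided that $\sum_i 1/k_i>1$. A typical admissible integer should then have many representations, and one approximates their number in mean square. For $x^2+y^3+z^5$ such an approximation is due to Vaughan [V1]. When $\sum_i 1/k_i<1$ the values are sparse and much less is known. Merikoski [Me] counts primes of the form $ax^2+by^3$ under a conjecture on Hecke eigenvalues. Unconditionally, Teräväinen [Te] showed that $\lambda(ax^2+by^3)$ takes both signs infinitely often.

In this paper we treat the exponents $(2,3,6)$, whose reciprocals sum to exactly $1$. Here the number of representations is bounded on average, and its fluctuations are as large as its mean. Its second moment was bounded, up to a slowly growing factor, by Robert [Ro] and by de la Bretèche and Tenenbaum [BT], using Hooley's $\Delta$-function [Ho]. The closely related problem of two squares, two cubes and two sixth powers was studied by Wooley [Wo]. These results do not give cancellation in sums of $\lambda$.

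We now fix our notation. Let $a,b,c$ be non-zero integers and let $\xi_1,\xi_2,\xi_3>0$. For large $N$ and an integer $d$ with $|d|\le N$, put
$$F(x,y,z)=ax^2+by^3+cz^6+d,\qquad X=\xi_1N^{1/2},\quad Y=\xi_2N^{1/3},\quad Z=\xi_3N^{1/6}.$$
Let $\mathcal B$ be the set of triples of positive integers with $x\le X$, $y\le Y$, $z\le Z$. An arithmetic function $f$ is extended to $\mathbb Z$ by $f(-n)=f(n)$ and $f(0)=0$.

**Theorem 1.1.** *As $N\to\infty$ we have, uniformly for $|d|\le N$,*
$$\frac1{|\mathcal B|}\sum_{(x,y,z)\in\mathcal B}\lambda(ax^2+by^3+cz^6+d)=o(1).$$
*The same holds for the Möbius function.*

The uniformity in $d$ means that the theorem applies, for instance, to $\lambda(N-x^2-y^3-z^6)$ for every large integer $N$. More generally, we can treat multiplicative functions which depend on $N$ and have a non-zero mean.

**Theorem 1.2.** *Let $\mathfrak m\in\mathbb C$, and for each $N$ let $f_N$ be a multiplicative function with $|f_N|\le1$. Suppose that for all fixed $t>0$, $q\ge1$ and $j$,*
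$$\sum_{\substack{1\le n\le tN\\ n\equiv j\ (\mathrm{mod}\ q)}}\big(f_N(n)-\mathfrak m\big)=o(N).\tag{1.1}$$
*Then, uniformly for $|d|\le N$,*
$$\frac1{|\mathcal B|}\sum_{(x,y,z)\in\mathcal B}f_N\big(F(x,y,z)\big)=\mathfrak m+o(1).$$

Write $P^+(n)$ for the largest prime factor of $n$, and $\rho$ for the Dickman function.

**Corollary 1.3.** *For fixed $u\ge1$, the proportion of $(x,y,z)\in\mathcal B$ with $P^+(F(x,y,z))\le N^{1/u}$ tends to $\rho(u)$. In particular, for every $\varepsilon>0$, a positive proportion of the values have a prime factor larger than $N^{1-\varepsilon}$.*

We know of no earlier case of Chowla's conjecture for a ternary diagonal polynomial with $\sum_i1/k_i\le1$. Our main estimate saves only a small power of $\log N$, which is not enough to detect prime values. The argument also does not reach the other two critical triples, $(2,4,4)$ and $(3,3,3)$.

## 2. Some useful lemmas

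Put $e(t)=e^{2\pi it}$ and $L=\log\log N$. Fix a smooth function $\omega:\mathbb R\to[0,1]$ with compact support in $(0,1)$, and let
$$r(n)=\sum_{\substack{(x,y,z)\in\mathcal B\\F(x,y,z)=n}}\omega(x/X),\qquad S(\alpha)=\sum_nr(n)e(n\alpha)=e(d\alpha)S_2(\alpha)S_3(\alpha)S_6(\alpha),$$
where
$$S_2(\alpha)=\sum_x\omega(x/X)e(a\alpha x^2),\qquad S_3(\alpha)=\sum_{1\le y\le Y}e(b\alpha y^3),\qquad S_6(\alpha)=\sum_{1\le z\le Z}e(c\alpha z^6).$$

In Sections 2–4 we fix $\beta\in\mathbb Q$ and a pair $(\ell_1,\ell_2)$ which is either $(1,1)$ or a pair of distinct primes. Implied constants may depend on $\varepsilon$ and on all the fixed data, but never on $d$. Set
$$B_2(\mathbf x)=a(\ell_1x_1^2-\ell_2x_2^2),\quad B_3(\mathbf y)=b(\ell_1y_1^3-\ell_2y_2^3),\quad B_6(\mathbf z)=c(\ell_1z_1^6-\ell_2z_2^6).$$
Sums over $\mathbf y$ and $\mathbf z$ run over the integer points of $[1,Y]^2$ and $[1,Z]^2$. For $k=2,3,6$ we separate the constant term by writing
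$$S_k(\ell_1\alpha+\beta)\overline{S_k(\ell_2\alpha)}=D_k+U_k(\alpha),\qquad U_k(\alpha)=\sum_{n}u_k(n)e(n\alpha),\quad u_k(0)=0.\tag{2.1}$$
Thus $|u_k(n)|$ is at most the number of representations of $n$ by $B_k$ in the relevant box. We have $D_k\ll N^{1/k}$, and $D_k=0$ if $\ell_1\ne\ell_2$.

Define the height of $\alpha\in\mathbb R/\mathbb Z$ by
$$H(\alpha)=\min_{q\ge1,\ j\in\mathbb Z}\big(q^2+N^2(q\alpha-j)^2\big)^{1/2}.$$
When we write $\alpha=j/q+\theta$, the pair $(q,j)$ attains this minimum. Then $(j,q)=1$ and $H(\alpha)\asymp q(1+N|\theta|)$. For an integer $\ell\neq0$ and a rational $\gamma$ with denominator $q'$, we have
$$H(\alpha)\ll N^{1/2},\qquad \operatorname{meas}\{H\le Q\}\ll \frac{Q^2}N,\qquad \frac1{|\ell|q'}\le\frac{H(\ell\alpha+\gamma)}{H(\alpha)}\le|\ell|q'.\tag{2.2}$$
Fix a smooth $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
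$$\eta_Q(\alpha)=\psi\big(H(\alpha)/Q\big),\qquad Q_1=N^{1/100},\qquad Q_2=N^{2/5}.$$

In $\mathrm{SL}_2(\mathbb R)$, let $\mathbf n(x)$ and $\bar{\mathbf n}(x)$ be the upper and lower unipotent matrices with entry $x$. Let $\mathbf a(v)=\operatorname{diag}(v^{1/2},v^{-1/2})$ and $g_\alpha=\mathbf n(\alpha)\mathbf a(1/N)$. The invariant height $\mathcal Y(g)=\max_{\gamma\in\mathrm{SL}_2(\mathbb Z)}\Im(\gamma gi)$ satisfies
$$\mathcal Y(g_\alpha)=N/H(\alpha)^2.$$
Derivatives on the group are always taken along left-invariant vector fields.

**Lemma 2.1.** *There are an integer $M_0$ and a smooth function $\Theta$ on $\Gamma_1(M_0)\backslash\mathrm{SL}_2(\mathbb R)$, both independent of $N$, such that*
$$D_2+U_2(\alpha)=N^{1/2}\Theta(g_\alpha).$$
*The function $\Theta$ and each of its derivatives are $O(\mathcal Y^{1/2})$. In particular, $U_2(\alpha)$ and $S_2(\alpha)^2$ are $O(N/H(\alpha))$.*

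*Proof.* This is the standard description of smooth theta sums; compare [Ma]. The Weil representation attached to $B_2$ satisfies
$$(\mathbf n(\alpha)\mathbf a(v)\varphi)(\mathbf x)=v^{1/2}e(\alpha B_2(\mathbf x))\varphi(v^{1/2}\mathbf x).$$
Take $\varphi(\mathbf x)=\omega(x_1/\xi_1)\omega(x_2/\xi_1)$ and
$$\Theta(g)=\sum_{\mathbf x\in\mathbb Z^2}e(a\beta x_1^2)(g\varphi)(\mathbf x).$$
This is invariant under a principal congruence subgroup and under $\mathbf n(1)$. Its finitely many left translates by $\mathrm{SL}_2(\mathbb Z)$, and their derivatives, are theta series of the same kind. On a Siegel set each of them is trivially $O(\mathcal Y^{1/2})$. The bound for $S_2$ is the case $\ell_1=\ell_2=1$, $\beta=0$. $\square$

Let $\kappa$ be the multiplicative function with $\kappa(p^{6i+1})=6p^{-i-1/2}$ and $\kappa(p^{6i+j})=p^{-i-1}$ for $2\le j\le6$. Then $\kappa(q)\ge q^{-1/2}$, and $\sum_q\kappa(q)^2q^{-\varepsilon}$ converges for every $\varepsilon>0$.

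**Lemma 2.2.** *Let $\alpha=j/q+\theta$. Then*
$$S_3(\alpha)\ll YH(\alpha)^{-1/3}+H(\alpha)^{1/2+\varepsilon},$$
*and if $H(\alpha)\ll Q_1$ then*
$$S_6(\alpha)\ll Z\kappa(q)(1+N|\theta|)^{-1/6}.$$
*The same bounds hold with $\alpha$ replaced on the left by $\ell_1\alpha+\beta$ or $\ell_2\alpha$. Moreover, for fixed $C$ and any $Q\ge1$,*
$$\int_{Q\le H(\alpha)\le CQ_1}|S(\alpha)|^2\,d\alpha\ll NQ^{-1/2}.\tag{2.3}$$

*Proof.* By [V3, Theorem 4.1], a Weyl sum of degree $k$ equals the normalized complete sum times the corresponding integral, with an error $O(q^{1/2+\varepsilon}(1+N|\theta|)^{1/2})$. The integral is $O(N^{1/k}(1+N|\theta|)^{-1/k})$. The normalized complete sum is $O(q^{-1/3})$ for $k=3$ and $O(\kappa(q))$ for $k=6$ [V3, Chapter 4]. Fixed dilations and rational shifts multiply $q$ by one of finitely many rationals, which does not affect these bounds.

In the range of (2.3) it follows that
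$$|S(\alpha)|^2\ll N^2H(\alpha)^{-5/3}\kappa(q)^2\ll N^2Q^{-1/2}\kappa(q)^2\big(q(1+N|\theta|)\big)^{-7/6}.$$
We integrate over $\theta$ and sum over $j$ and $q$. $\square$

**Lemma 2.3.** *We have*
$$\sum_n|u_2(n)|^2\ll N\log N,\qquad\sum_n|u_3(n)|^2\ll Y^2.$$
*The number of pairs $\mathbf z\ne\mathbf z'$ with $B_6(\mathbf z)=B_6(\mathbf z')\ne0$ is $O(Z^{5/3})$.*

*Proof.* The first bound follows from Lemma 2.1, (2.2) and Parseval's identity.

Heath-Brown [HB2] proved that a smooth surface of degree $k\ge3$ in $\mathbb P^3$ has $O(B^{4/3+16/(9k)+\varepsilon})$ rational points of height at most $B$ outside its lines. A diagonal surface has $3k^2$ lines, and on each of them the four monomials cancel in pairs. For $k=3$ the exponent is less than $2$ and the lines contribute $O(Y^2)$, which gives the second bound. For $k=6$ the exponent is less than $5/3$, and a point with positive coordinates on a line has $\mathbf z=\mathbf z'$ or $B_6(\mathbf z)=0$. $\square$

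The next lemma is the classical evaluation of diagonal congruences by Jacobi sums [IR, Chapter 8].

**Lemma 2.4.** *Let $p\nmid6abc\ell_1\ell_2$.*

1. *Suppose that $p\equiv1\pmod3$, and let $t_p\in\{0,3\}$ be the number of cube roots of $\ell_2/\ell_1$ modulo $p$. The congruence $B_3(\mathbf y)\equiv m\pmod p$ has $1+t_p(p-1)$ solutions if $p\mid m$. Otherwise it has*
$$p+1-t_p+2\Re\big(\chi(m)\mathcal J\big)$$
*solutions, where $\chi$ is a character of order $3$, and $\mathcal J$ is independent of $m$ with $|\mathcal J|=\sqrt p$.*
2. *The congruence $B_6(\mathbf z)\equiv m\pmod p$ has at most $6p$ solutions. It has $p+O(\sqrt p)$ solutions if $p\nmid m$.*
3. *The congruence $B_3(\mathbf y)+B_6(\mathbf z)\equiv m\pmod p$ has $p^3+O(p^{3/2})$ solutions if $p\nmid m$, and $p^3+O(p^2)$ otherwise.*

Finally we need a bound for Fourier coefficients along a closed horocycle. It is of a well-known type (see [Ve, MV]). We include a proof because we need the factor $N^{7/64}$ to be attached to an $L^1$ norm.

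**Lemma 2.5.** *There is an absolute constant $C$ with the following property. Let $\Phi$ be smooth and compactly supported on $\Gamma_1(M)\backslash\mathrm{SL}_2(\mathbb R)$, and let $\mathcal S_i(\Phi)$ be the sum of the $L^i$ norms of its derivatives of order at most $C$. Then for $0<|h|\ll N$,*
$$\int_0^1\Phi(g_\alpha)e(-h\alpha)\,d\alpha\ll M^CN^{-1/2+\varepsilon}\big(N^{7/64}\mathcal S_1(\Phi)+\mathcal S_2(\Phi)\big).$$

*Proof.* Write $c_h(\Psi;v)=\int_0^1\Psi(\mathbf n(x)\mathbf a(v))e(-hx)\,dx$. Decompose $\Phi$ into its constant, cuspidal and continuous parts. The constant part contributes nothing. Let $\Psi$ be one of the other two, and put $\vartheta=7/64$ in the cuspidal case and $\vartheta=0$ in the continuous case.

The Kim–Sarnak bound [KS] and the temperedness of the continuous spectrum give the following two facts (see [Ve, Section 9]).

- The normalized Hecke operator $T_h$ has norm $O(M^{O(1)}h^{\vartheta+\varepsilon})$ on the subspace in question. This includes the case $(h,M)>1$.
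- Matrix coefficients at $\mathbf a(v)$, for $v\ll1$, are $O(v^{1/2-\vartheta-\varepsilon})$ times $L^2$ Sobolev norms of the two vectors.

For $h\ge1$ the definition of $T_h$ gives
$$c_{\pm h}(\Psi;1/N)=h^{-1/2}c_{\pm1}(T_h\Psi;h/N).$$

We next express $c_{\pm1}(\Psi';v)$, for $v\ll1$, through matrix coefficients. Use a partition of unity to write the $x$-integral with a smooth, compactly supported weight. For a cutoff $\chi_0$ equal to $1$ near $0$, every smooth $\phi$ satisfies
$$\phi(0)=\frac1{9!}\int_0^\infty s^9(\chi_0\phi)^{(10)}(s)\,ds.$$
Apply this in both variables to $(s,u)\mapsto\Psi'(\mathbf n(x)\mathbf a(e^s)\bar{\mathbf n}(u)\mathbf a(v))$. Since $\bar{\mathbf n}(u)\mathbf a(v)=\mathbf a(v)\bar{\mathbf n}(uv)$, the derivatives in $s$ and $u$ are bounded combinations of derivatives of $\Psi'$. Hence $c_{\pm1}(\Psi';v)$ is a sum of boundedly many integrals
$$\int_{\mathrm{SL}_2(\mathbb R)}P(g)(D\Psi')(g\mathbf a(v))\,dg,$$
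where $D$ has bounded order, and $P$ has fixed compact support and bounded $C^8$ norm. After periodizing $P$, these are matrix coefficients. Therefore
$$c_{\pm h}(\Psi;1/N)\ll M^{O(1)}N^{-1/2+\vartheta+\varepsilon}\|\mathcal D^{k}\Psi\|_2$$
for an absolute $k$, where $\mathcal D=1-\sum_iX_i^2$ for a basis $X_i$ of the Lie algebra.

This settles the continuous part. A cuspidal function $\phi$ satisfies $\|\phi\|_\infty\ll M^{O(1)}\|\mathcal D^{k'}\phi\|_2$ for an absolute $k'$, by the Sobolev inequality and the vanishing of its constant terms. By duality, the cuspidal part satisfies $\|\mathcal D^k\Psi\|_2\ll M^{O(1)}\|\mathcal D^{k+k'}\Phi\|_1$. $\square$

### 2.1. Outline of the proof

By the orthogonality criterion of Kátai [Kat] (see also [BSZ]), it is enough to show that the minor arc part of $r(n)$ does not correlate with its own dilates. Cauchy's inequality bounds such a correlation by $N(\log N)^{1/2}$, whereas we need $o(N)$.

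We gain the missing factor from the values of $B_3$. Their distribution modulo each prime $p\equiv1\pmod3$ is slightly non-uniform. As in Kakutani's theorem on product measures [Kak], these small biases accumulate. Most values of $B_3$ turn out to lie in a union of residue classes of density about
$$(\log N)^{-(1+\log3)/2}.$$
Since $(1+\log3)/2>1$, applying Cauchy's inequality only over these classes is enough. Lemma 2.5 controls the off-diagonal terms that this creates, and an upper bound sieve handles the remaining values of $B_3$.

The use of multiplicative structure to save logarithms at the limit of the circle method goes back to Hooley [Ho] and Vaughan [V2].

## 3. Main proposition

**Proposition 3.1.** *There is $\delta>0$ such that*
$$\int_0^1\big(1-\eta_{Q_1}(\alpha)\big)S(\ell_1\alpha+\beta)\overline{S(\ell_2\alpha)}\,d\alpha=\mathbf 1_{\ell_1=\ell_2}\sum_{(x,y,z)\in\mathcal B}\omega(x/X)^2e\big(\beta F(x,y,z)\big)+O\Big(\frac N{(\log N)^\delta}\Big).$$

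Put $d'=(\ell_1-\ell_2)d$. By (2.1),
$$S(\ell_1\alpha+\beta)\overline{S(\ell_2\alpha)}=e(\beta d+d'\alpha)\prod_{k=2,3,6}\big(D_k+U_k(\alpha)\big).$$
We first dispose of the terms containing some $D_k$. These occur only when $\ell_1=\ell_2=1$, so that $d'=0$.

The product $D_2D_3D_6$ gives the main term, with an error $O(Q_1^2)$. In a mixed term, the part weighted by $\eta_{Q_1}$ is trivially $O(NQ_1^2/Z)$. As for the complete integrals, we have $\int U_k=0$, and the divisor bound gives $u_2(n),u_3(n)\ll N^\varepsilon$. Hence
$$\Big|D_2\int U_3U_6\Big|+\Big|D_3\int U_2U_6\Big|+\Big|D_6\int U_2U_3\Big|\ll N^\varepsilon(XZ^2+YZ^2+ZY^2)\ll N^{5/6+\varepsilon}.$$

It remains to prove that
$$I:=\int_0^1(1-\eta_{Q_1})\,U_2U_3U_6\,e(d'\alpha)\,d\alpha\ll N(\log N)^{-\delta}.\tag{3.1}$$

### 3.1. The weight $w$

**Lemma 3.2.** *There are $\delta_0>0$ and a function $w:\mathbb Z\to\mathbb R$, depending on $N$, with the following properties.*

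1. *We have $w(m)=\sum_\gamma c(\gamma)e(\gamma m)$, where the $\gamma$ are rationals with denominators at most $N^{o(1)}$, and $\sum_\gamma|c(\gamma)|\le N^{o(1)}$.*
2. *We have $\sum_{\mathbf y}\big(1-w(B_3(\mathbf y))\big)^2\ll Y^2(\log N)^{-\delta_0}$.*
3. *Uniformly for $0<|m|\le N^2$, we have $\sum_{\mathbf z}w\big(m-B_6(\mathbf z)\big)^2\ll Z^2(\log N)^{-1.01}$.*

*Proof.* Let $\mathcal Q$ be the set of primes $p\equiv1\pmod3$ with $p_0<p\le N^{1/L^3}$, where $p_0$ is a large constant. Then $\sum_{p\in\mathcal Q}1/p=(1/2+o(1))L$. For $p\in\mathcal Q$ put
$$\nu_p(m)=\frac1p\#\{\mathbf y\bmod p:B_3(\mathbf y)\equiv m\},\qquad A_p(m)=\log\max\big(\nu_p(m),10^{-3}\big),$$
and let $A=\sum_{p\in\mathcal Q}A_p$. By Lemma 2.4 we have $|A_p|\le7$, and $A_p(m)\ll p^{-1/2}$ when $p\nmid m$.

Let $K$ be the probability density on $\mathbb R$ proportional to
$$\Big(\frac{\sin(1000t/L)}{1000t/L}\Big)^{2\lceil L\rceil}.$$
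Its mass on $|t|\ge L/100$ is $O(e^{-4L})$. The function $W(t)=\int_{-\infty}^{t-1.03L}K$ takes values in $[0,1]$, and
$$W(t)\ll e^{-4L}\quad(t\le1.02L),\qquad 1-W(t)\ll e^{-4L}\quad(t\ge1.04L).\tag{3.2}$$
It is entire of exponential type at most $4000$, so Bernstein's inequality gives $|W^{(i)}|\le4000^i$ on $\mathbb R$. Truncating its Taylor series, in the manner of [RS], we define
$$w(m)=\sum_{i<J}\frac{W^{(i)}(0)}{i!}A(m)^i,\qquad J=\lceil L^2\rceil.$$
Part 1 follows on expanding each $A_p$ in additive characters, because $N^{J/L^3}=N^{o(1)}$.

By part 1, the averages in parts 2 and 3 differ by $O(N^{-1/7})$ from the averages over all $\mathbf y$ or $\mathbf z$ modulo $\prod_{p\in\mathcal Q}p$. We write $\mathbb E$ and $\mathbb P$ for either of these two complete averages. In both, the $A_p$ are independent.

Suppose first that the argument is $B_3(\mathbf y)$. For $p\nmid m$ we have
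$$\nu_p(m)-1=\frac{1-t_p+2\Re(\chi(m)\mathcal J)}p,$$
and $2\Re(\chi(m)\mathcal J)$ has mean $0$ and mean square $2p$. Expanding $\nu\log\nu$ to second order at $\nu=1$, and adding the class $m\equiv0$, we obtain
$$\mathbb EA_p=\frac1p\sum_{m\bmod p}\nu_p(m)A_p(m)=\frac{2-t_p+t_p\log t_p}p+O(p^{-3/2}),\tag{3.3}$$
where $0\log0=0$.

Suppose next that the argument is $m-B_6(\mathbf z)$. Parts 2 and 3 of Lemma 2.4 give $\mathbb Ee^{A_p}=1+O(1/p)$. More precisely,
$$\mathbb Ee^{A_p}\le1+\frac{0.006}p+O(p^{-3/2})\qquad\text{if }p\nmid m.\tag{3.4}$$

In both cases the argument is divisible by $p$ with probability $O(1/p)$, so $\mathbb EA_p^2\ll1/p$. The estimates above then give $\mathbb EA_p\ll1/p$ in both cases. It follows that $\mathbb Ee^{\pm sA_p}\le1+O(e^{7s}/p)$ for $s\ge1$. Taking $s=(\log L)/14$, we get $\mathbb Ee^{s|A|}\le\exp(O(L^{3/2}))$. Taylor's theorem and the inequality $A^{2J}\le(2J)!\,s^{-2J}e^{s|A|}$ now give
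$$\mathbb E\big(w-W(A)\big)^2\le\frac{4000^{2J}}{J!^2}\,\mathbb EA^{2J}\le\Big(\frac{8000}s\Big)^{2J}\exp\big(O(L^{3/2})\big)\ll e^{-4L}.\tag{3.5}$$

We prove part 2. The numerator in (3.3) is $2$ if $t_p=0$, and $3\log3-1$ if $t_p=3$. By the Chebotarev density theorem, the primes $p\equiv1\pmod 3$ with $t_p=3$ have density at least $1/6$ among all primes. Hence
$$\mathbb EA\ge\Big(1+\frac{3\log3-3}6+o(1)\Big)L\ge1.049L$$
for large $N$. For $0<s\le1$ we have $\mathbb Ee^{-s(A-\mathbb EA)}\le\exp(O(s^2L))$, and so
$$\mathbb P(A\le1.04L)\le\exp\big(-0.009sL+O(s^2L)\big).$$
We choose $s$ to be a small constant and apply (3.2) and (3.5).

For part 3, (3.4) gives
$$\mathbb P(A\ge1.02L)\le e^{-1.02L}\,\mathbb Ee^A\ll e^{-(1.017+o(1))L}\prod_{p\mid m}\Big(1+\frac{O(1)}p\Big).$$
The product is $L^{O(1)}$, and we conclude by (3.2) and (3.5) again. $\square$

Let
$$U_3'(\alpha)=\sum_mu_3(m)w(m)e(m\alpha),\qquad U_3''=U_3-U_3',\qquad \Psi(\alpha)=U_2(\alpha)U_6(\alpha)e(d'\alpha).$$
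Then $I=I_1-I_2+I_3+I_4$, where
$$I_1=\int U_3''\Psi,\quad I_2=\int\eta_{Q_1}U_3''\Psi,\quad I_3=\int(\eta_{Q_2}-\eta_{Q_1})U_3'\Psi,\quad I_4=\int(1-\eta_{Q_2})U_3'\Psi.$$

### 3.2. The terms $I_1$ and $I_2$

**Lemma 3.3.** *We have $I_1,I_2\ll N(\log N)^{-\delta_0/3}$.*

*Proof.* By orthogonality,
$$|I_1|\le\sum_{\mathbf y}\big|1-w(B_3(\mathbf y))\big|\sum_{\mathbf z}\big|u_2(-d'-B_3(\mathbf y)-B_6(\mathbf z))\big|.$$
We apply Proposition 4.1 below. There are $O(Y)$ vectors $\mathbf y$ with $B_3(\mathbf y)=-d'$, and they contribute $O(YZ^2N^\varepsilon)$. For all other $\mathbf y$ the inner sum is $O(Z^2(\log N)^\varepsilon)$. Cauchy's inequality and Lemma 3.2(2) give the bound for $I_1$.

Put $V(m)=\int\eta_{Q_1}(\alpha)\Psi(\alpha)e(m\alpha)\,d\alpha$, so that $I_2=\sum_mu_3(m)(1-w(m))V(m)$. By Cauchy's inequality and Lemma 3.2(2), it suffices to show that
$$\Big(\sum_{\mathbf y}|V(B_3(\mathbf y))|^2\Big)^{1/2}\ll YZ^2.\tag{3.6}$$

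On the support of $\eta_{Q_1}$, Lemmas 2.1 and 2.2 give
$$\Psi(j/q+\theta)\ll NZ^2q^{-1}\kappa(q)^2(1+N|\theta|)^{-4/3}.$$
For $q\le Y$, the bound for complete cubic sums shows that $B_3(\mathbf y)$ lies in any given class modulo $q$ for $O(Y^2q^{-2/3+\varepsilon})$ vectors $\mathbf y$. Thus, for any coefficients $c_j$,
$$\sum_{\mathbf y}\Big|\sum_{j\bmod q}c_je\Big(\frac{jB_3(\mathbf y)}q\Big)\Big|^2\ll Y^2q^{1/3+\varepsilon}\sum_j|c_j|^2.$$
We use this for each $q$ and $\theta$. By Minkowski's inequality, the left side of (3.6) is
$$\ll YZ^2\sum_qq^{-1/3+\varepsilon}\kappa(q)^2\int_{\mathbb R}\frac{N\,d\theta}{(1+N|\theta|)^{4/3}}\ll YZ^2.\qquad\square$$

### 3.3. The term $I_3$

**Lemma 3.4.** *We have $I_3\ll N^{1-1/150+\varepsilon}$.*

*Proof.* This is a pruning argument of the kind introduced by Brüdern [Br]. Consider the set where $Q\le H(\alpha)\le2Q$, with $Q_1\le Q\le2Q_2$. There we have $U_2\ll N/Q$. Also $U_3'(\alpha)=\sum_\gamma c(\gamma)U_3(\alpha+\gamma)$, so Lemma 3.2(1), (2.2) and Lemma 2.2 give
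$$U_3'(\alpha)\ll N^\varepsilon\big(Y^2Q^{-2/3}+Q\big).$$

Cover the set by the intervals $|\alpha-j/q|\le2Q/(qN)$ with $q\le2Q$, and use
$$|U_6(\alpha)|\ll|S_6(\ell_1\alpha+\beta)|^2+|S_6(\ell_2\alpha)|^2+Z.$$
Summing over all $j\bmod q$ and applying the divisor bound, we find that
$$\int_{H\le2Q}|U_6|\ll\frac QN\sum_{q\le2Q}\#\{\mathbf z:q\mid c\ell_1\ell_2(z_1^6-z_2^6)\}\ll\frac{Q}{N^{1-\varepsilon}}\,(QZ+Z^2).$$

The set therefore contributes
$$\ll N^\varepsilon\big(Y^2Q^{-2/3}+Q\big)(QZ+Z^2)\ll N^\varepsilon\big(N^{29/30}+NQ_1^{-2/3}\big).$$
We sum over dyadic values of $Q$. $\square$

### 3.4. The term $I_4$

**Lemma 3.5.** *We have $I_4\ll N(\log N)^{-1/200}$.*

*Proof.* Write $\phi(\alpha)=(1-\eta_{Q_2}(\alpha))U_2(\alpha)=\sum_{t\in\mathbb Z}v(t)e(t\alpha)$. Then
$$I_4=\sum_mu_3(m)w(m)\sum_nu_6(n)v(-m-n-d').$$
Cauchy's inequality and Lemma 2.3 give
$$|I_4|^2\ll Y^2\sum_{m\in\mathbb Z}w(m)^2\Big|\sum_nu_6(n)v(-m-n-d')\Big|^2=Y^2(\Sigma_0+\Sigma_1).$$
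Here $\Sigma_0$ collects the terms with $n=n'$ on opening the square, and $\Sigma_1$ collects the rest.

We begin with
$$\Sigma_0=\sum_t|v(t)|^2\sum_n|u_6(n)|^2w(-t-d'-n)^2.$$
By Lemma 2.3 and the bound $w\ll N^\varepsilon$, the inner sum is at most
$$\sum_{\mathbf z}w\big(-t-d'-B_6(\mathbf z)\big)^2+O(Z^{5/3}N^\varepsilon).$$
This is always $O(Z^2N^\varepsilon)$. By Lemma 3.2(3) it is $O(Z^2(\log N)^{-1.01})$ when $0<|t+d'|\le N^2$.

The remaining values of $t$ are negligible. Indeed, Proposition 4.1, Lemma 2.1 and (2.2) give
$$|v(-d')|\le|u_2(-d')|+\int\eta_{Q_2}|U_2|\ll Q_2.$$
Also $\eta_{Q_2}'\ll N$, so $\|\phi'\|_2^2\ll N^3\log N$, and the terms with $|t+d'|>N^2$ have $\sum|v(t)|^2\ll1$.

Since $\sum_t|v(t)|^2\ll N\log N$ by Lemma 2.3, we conclude that
$$\Sigma_0\ll NZ^2(\log N)^{-1/100}.\tag{3.7}$$

For $\Sigma_1$ we expand $w^2$ using Lemma 3.2(1). This gives
$$\Sigma_1\ll Z^4N^\varepsilon\max_{\gamma,h}\Big|\int_0^1\phi(\alpha-\gamma)\overline{\phi(\alpha)}e(h\alpha)\,d\alpha\Big|,$$
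where $0<|h|\ll N$ and $\gamma$ has denominator $q\le N^{o(1)}$. By Lemma 2.1 we have $\phi(\alpha)=N^{1/2}\Theta_0(g_\alpha)$, where
$$\Theta_0=\big(\Theta-N^{-1/2}D_2\big)\Big(1-\psi\big(Q_2^{-1}(N/\mathcal Y)^{1/2}\big)\Big).$$
This function is smooth, because $\mathcal Y$ is smooth where $\mathcal Y>1$. It is supported on $\mathcal Y\le N^{1/5}$, and it and its derivatives are $O(\mathcal Y^{1/2})$ uniformly in $N$. Their $L^2$ norms are therefore $O((\log N)^{1/2})$, and their $L^4$ norms are $O(N^{1/20})$.

The function $\Phi(g)=\Theta_0(\mathbf n(-\gamma)g)\overline{\Theta_0(g)}$ is invariant under $\Gamma_1(M_0q^2)$. By Cauchy's inequality,
$$\mathcal S_1(\Phi)\ll N^\varepsilon,\qquad\mathcal S_2(\Phi)\ll N^{1/10+\varepsilon}.$$
Lemma 2.5 now gives
$$\Sigma_1\ll Z^4N^{1/2+7/64+\varepsilon}\ll Z^2N^{19/20}.$$
Together with (3.7) and $Y^2Z^2\asymp N$, this proves the lemma. $\square$

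Lemmas 3.3–3.5 give (3.1), and with it Proposition 3.1.

## 4. Upper bounds for divisor sums

We now prove the bound used for $I_1$ and $I_4$. The method is that of Erdős, Shiu [Sh] and Nair–Tenenbaum [NT]. It simplifies here because we can afford to lose $(\log N)^\varepsilon$.

**Proposition 4.1.** *We have $u_2(n)\ll N^\varepsilon$. Moreover, uniformly for $0<|m|\ll N$,*
$$\sum_{\mathbf z}\big|u_2(m-B_6(\mathbf z))\big|\ll Z^2(\log N)^\varepsilon.$$

We first find a majorant for $u_2$. Here $\tau$ denotes the divisor function.

**Lemma 4.2.** *There is a function $G$ with $0\le G\le\tau$ such that $u_2(n)\ll G(|n|)$ for $n\ne0$, such that $G(n_1n_2)\le G(n_1)\tau(n_2)$ for coprime $n_1,n_2$, and such that*
$$\sum_{n\le N}\frac{G(n)}n\ll(\log N)^{1+\varepsilon}.$$

*Proof.* Suppose that $\ell_1=\ell_2=1$. A representation of $n$ is determined by the divisor $x_1+x_2\asymp X$ of $n$. We may therefore take Hooley's function
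$$G(n)=\Delta(n)=\max_s\#\{k\mid n:e^s<k\le e^{s+1}\}.$$
It satisfies $\Delta(n_1n_2)\le\Delta(n_1)\tau(n_2)$ and $\sum_{n\le x}\Delta(n)\ll x(\log x)^\varepsilon$; see [HT].

Suppose that $\ell_1\ne\ell_2$. The number $\ell_1x_1+x_2\sqrt{\ell_1\ell_2}$ has norm $\ell_1n/a$ and size $\asymp X$. An ideal of $\mathbb Q(\sqrt{\ell_1\ell_2})$ has $O(1)$ generators of this size. We take $G$ to be multiplicative, with $G(p^i)=i+1$ for $p\mid a\ell_1$, and with $G(p^i)$ the number of ideals of norm $p^i$ otherwise. $\square$

*Proof of Proposition 4.1.* The first assertion follows from $G\le\tau$.

Put $P(\mathbf z)=|m-B_6(\mathbf z)|$, and discard the $\mathbf z$ with $P(\mathbf z)=0$. Let $\sigma(n)$ be the proportion of $\mathbf z\bmod n$ with $n\mid P(\mathbf z)$. This function is multiplicative. For $p\nmid6abc\ell_1\ell_2$, Lemma 2.4 gives $\sigma(p)\le6/p$, and gives $\sigma(p)=1/p+O(p^{-3/2})$ if also $p\nmid m$. For all $p$ we have
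$$\sigma(p^i)\ll\min\big(p^{-2},p^{-i/6}\big)\qquad(i\ge2).\tag{4.1}$$
The first bound follows from Hensel's lemma, treating $\mathbf z\equiv0\pmod p$ separately. The second follows by fixing $z_2$ and counting sixth roots.

Landreau's inequality [La] gives $\tau(n)^2\ll\sum_{k\mid n,\ k\le n^{1/7}}\tau(k)^{C}$ for some constant $C$. Hence
$$\sum_{\mathbf z}\tau(P(\mathbf z))^2\ll Z^2(\log N)^{O(1)}.\tag{4.2}$$

Let $R=N^{1/(\varepsilon L)}$, and let $n(\mathbf z)$ be the largest divisor of $P(\mathbf z)$ composed of primes up to $R$. If $n(\mathbf z)>Z^{1/4}$, then $n(\mathbf z)$ has a divisor in $(Z^{1/4},RZ^{1/4}]$. We apply Rankin's trick with $s=B/\log R$, where $B$ is a constant. The number of such $\mathbf z$ is
$$\ll Z^{2-s/4}\prod_{p\le R}\Big(1+\frac{6p^s}p+O(p^{-3/2})\Big)\ll_BZ^2(\log N)^{6-B\varepsilon/24}.$$
If $B$ is large enough, these $\mathbf z$ contribute $O(Z^2)$, by (4.2) and Cauchy's inequality.

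Now let $n\le Z^{1/4}$. If $n(\mathbf z)=n$, then $P(\mathbf z)/n$ has at most $\varepsilon L+1$ prime factors, so
$$G(P(\mathbf z))\ll G(n)(\log N)^\varepsilon.$$
We apply Selberg's upper bound sieve in each of the $n^2\sigma(n)$ relevant classes modulo $n$. The number of $\mathbf z$ with $n(\mathbf z)=n$ is
$$\ll Z^2\sigma(n)\prod_{\substack{p_0<p\le R\\p\nmid nm}}\big(1-\sigma(p)\big)\ll\frac{Z^2\sigma(n)L^2}{\log N},$$
where $p_0$ is a large constant.

It remains to bound $\sum_{n\le N}G(n)\sigma(n)$. Write $n=n_1n_2$, where $n_1$ is the product of the primes $p\,\|\,n$ with $p\nmid6abc\ell_1\ell_2m$. By (4.1),
$$\sum_{n_2}\tau(n_2)\sigma(n_2)\ll\prod_{p\mid m}\Big(1+\frac{12}p\Big)\ll L^{12}.$$
Also $\sigma(n_1)\ll n_1^{-1}\sum_{k\mid n_1}k^{-1/3}$, so Lemma 4.2 gives
$$\sum_{n_1\le N}G(n_1)\sigma(n_1)\ll\sum_k\frac{\tau(k)}{k^{4/3}}\sum_{n\le N}\frac{G(n)}n\ll(\log N)^{1+\varepsilon}.$$
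Altogether the sum in the proposition is $O(Z^2(\log N)^{3\varepsilon})$, which suffices. $\square$

## 5. Proof of Theorem 1.1

From now on, implied constants without a subscript depend only on $a,b,c$ and the $\xi_i$. For fixed $Q\ge1$ define $r_Q$ by
$$\sum_{n\in\mathbb Z}r_Q(n)e(n\alpha)=S^\flat(\alpha):=\big(1-\eta_Q(\alpha)\big)S(\alpha).$$

**Lemma 5.1.** *Let $\mathcal P$ be a finite set of primes not dividing $a$. If $Q$ is large in terms of $\mathcal P$ and $\omega$, and $N$ is large enough, then*
$$\sum_n|r_Q(n)|^2\ll N,\qquad\sum_m|r_Q(pm)|^2\ll\frac Np,\qquad\Big|\sum_mr_Q(pm)\overline{r_Q(p'm)}\Big|\le\frac N{|\mathcal P|^2}$$
*for all $p,p'\in\mathcal P$ with $p\ne p'$.*

*Proof.* Consider $\int_0^1S^\flat(\ell_1\alpha+\beta)\overline{S^\flat(\ell_2\alpha)}\,d\alpha$, and insert $1=\eta_{Q_1}(\alpha)+(1-\eta_{Q_1}(\alpha))$. By Cauchy's inequality, (2.2) and (2.3), the first part is $O_{\ell_1,\ell_2,\beta,\omega}(NQ^{-1/2})$. In the second part, (2.2) allows us to replace $S^\flat$ by $S$ once $N$ is large. Proposition 3.1 then shows that the integral is
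$$\mathbf 1_{\ell_1=\ell_2}\sum_{(x,y,z)\in\mathcal B}\omega(x/X)^2e\big(\beta F(x,y,z)\big)+O_{\ell_1,\ell_2,\beta,\omega}\big(NQ^{-1/2}\big).$$

The choices $(\ell_1,\ell_2,\beta)=(1,1,0)$ and $(p',p,0)$ give the first and third bounds. For the second, take $\ell_1=\ell_2=1$ and average over $\beta=j/p$ with $j\bmod p$. The main term is then at most the number of triples with $p\mid F(x,y,z)$. This is $O(N/p)$, since each pair $(y,z)$ leaves at most two classes for $x$ modulo $p$. $\square$

Choose $T\asymp N$ such that $|F|\le T$ on $\mathcal B$ for all $|d|\le N$. The next lemma is Kátai's argument, adapted to a sequence which is only bounded in mean square.

**Lemma 5.2.** *Let $0<\varepsilon<1$. There is $Q$ such that, for all large $N$ and all multiplicative $f$ with $|f|\le1$,*
$$\sum_{|n|\le T}f(n)r_Q(n)\ll\varepsilon N.$$

*Proof.* Choose $\mathcal P$ with $\Lambda:=\sum_{p\in\mathcal P}1/p\ge\varepsilon^{-3}$, and take $Q$ as in Lemma 5.1. The Turán–Kubilius inequality gives
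$$\sum_{0<|n|\le T}\Big(\sum_{p\in\mathcal P,\ p\mid n}1-\Lambda\Big)^2\ll N\Lambda.$$
By Cauchy's inequality and Lemma 5.1, our sum therefore equals
$$\frac1\Lambda\sum_{p\in\mathcal P}\ \sum_{0<|m|\le T/p}f(pm)r_Q(pm)+O\big(N\Lambda^{-1/2}\big).$$

Replacing $f(pm)$ by $f(p)f(m)$ affects only the $m$ divisible by $p$. By Cauchy's inequality and Lemma 5.1, it changes the inner sum by $O(Np^{-3/2})$.

Split $\mathcal P$ into the blocks $\mathcal P\cap(P,(1+\varepsilon^2)P]$, where $P$ runs over the non-negative powers of $1+\varepsilon^2$. In each block, replace the range of $m$ by $0<|m|\le T/P$. In the same way, this changes the inner sum by $O(\varepsilon N/p)$. The two changes cost $O(\varepsilon N)$ in total.

For a single block, Lemma 5.1 gives
$$\Big|\sum_{0<|m|\le T/P}f(m)\sum_pf(p)r_Q(pm)\Big|^2\ll\frac NP\sum_{p,p'}\Big|\sum_{m\in\mathbb Z}r_Q(pm)\overline{r_Q(p'm)}\Big|\ll\frac{N^2}P.$$
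Since $\sum_PP^{-1/2}\ll\varepsilon^{-2}$, the blocks contribute $O(\varepsilon^{-2}N/\Lambda)=O(\varepsilon N)$. $\square$

We can now prove the theorem. Given $\varepsilon$, choose $\omega$ with $\int\omega\ge1-\varepsilon$, and then choose $Q$ as in Lemma 5.2. Inserting the weight $\omega(x/X)$ into the sum over $\mathcal B$ costs $O(\varepsilon N)$. Hence, for every multiplicative $f$ with $|f|\le1$,
$$\sum_{(x,y,z)\in\mathcal B}f\big(F(x,y,z)\big)=\int_0^1\eta_Q(\alpha)S(\alpha)\sum_{0<|n|\le T}f(n)e(-n\alpha)\,d\alpha+O(\varepsilon N).\tag{5.1}$$

On the support of $\eta_Q$ we have $\alpha=j/q+\theta$ with $q\le2Q$ and $|\theta|\le2Q/N$. For $f=\lambda$ or $f=\mu$, the prime number theorem in arithmetic progressions and partial summation show that the sum over $n$ is $o(N)$, uniformly on this set. By (2.2) we have $\int\eta_Q|S|\ll Q^2$. So the right side of (5.1) is $O(\varepsilon N)$ for large $N$. As $\varepsilon$ is arbitrary and $|\mathcal B|\asymp N$, Theorem 1.1 follows.

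## 6. Proof of Theorem 1.2

Formula (5.1) is uniform in $f$. We apply it to $f_N$ and to the constant function $1$, and subtract $\mathfrak m$ times the second identity from the first. There are only $O(YZ)$ triples with $F=0$, so
$$\sum_{(x,y,z)\in\mathcal B}f_N\big(F(x,y,z)\big)-\mathfrak m|\mathcal B|=\int_0^1\eta_Q(\alpha)S(\alpha)\sum_{0<|n|\le T}\big(f_N(n)-\mathfrak m\big)e(-n\alpha)\,d\alpha+O(\varepsilon N).$$

The summands in (1.1) are bounded, so (1.1) holds uniformly for bounded $t$. By partial summation, the sum over $n$ is $o(N)$ uniformly on the support of $\eta_Q$. We let $N\to\infty$ and then $\varepsilon\to0$.

## 7. Proof of Corollary 1.3

Let $f_N$ be the indicator function of the integers with no prime factor above $N^{1/u}$. It is multiplicative. For fixed $t$ and $q$ and $(j,q)=1$, Buchstab [Bu] showed that
$$\sum_{\substack{1\le n\le tN\\n\equiv j\ (\mathrm{mod}\ q)}}f_N(n)=\big(\rho(u)+o(1)\big)\frac{tN}q.$$
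The same formula for arbitrary $j$ follows on dividing by $(j,q)$. Thus (1.1) holds with $\mathfrak m=\rho(u)$, and Theorem 1.2 gives the first statement. The second follows because $\rho(u)<1$ for $u>1$.

## References

[BSZ] J. Bourgain, P. Sarnak and T. Ziegler, *Disjointness of Moebius from horocycle flows*, in From Fourier Analysis and Number Theory to Radon Transforms and Geometry, Springer, 2013.

[BT] R. de la Bretèche and G. Tenenbaum, *Mean values of arithmetic functions and application to sums of powers*, preprint, 2024.

[Br] J. Brüdern, *A problem in additive number theory*, Math. Proc. Cambridge Philos. Soc. 103 (1988).

[Bu] A. A. Buchstab, *On those numbers in an arithmetic progression all prime factors of which are small in order of magnitude*, Dokl. Akad. Nauk SSSR 67 (1949).

[Ch] S. Chowla, *The Riemann Hypothesis and Hilbert's Tenth Problem*, Gordon and Breach, 1965.

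[FH] N. Frantzikinakis and B. Host, *Higher order Fourier analysis of multiplicative functions and applications*, J. Amer. Math. Soc. 30 (2017).

[FI] J. Friedlander and H. Iwaniec, *The polynomial $X^2+Y^4$ captures its primes*, Ann. of Math. 148 (1998).

[GT] B. Green and T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010).

[GTZ] B. Green, T. Tao and T. Ziegler, *An inverse theorem for the Gowers $U^{s+1}[N]$-norm*, Ann. of Math. 176 (2012).

[HT] R. R. Hall and G. Tenenbaum, *Divisors*, Cambridge University Press, 1988.

[HB1] D. R. Heath-Brown, *Primes represented by $x^3+2y^3$*, Acta Math. 186 (2001).

[HB2] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).

[He1] H. A. Helfgott, *Root numbers and the parity problem*, thesis, arXiv:math/0305435.

[He2] H. A. Helfgott, *The parity problem for reducible cubic forms*, arXiv:math/0408142.

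[He3] H. A. Helfgott, *The parity problem for irreducible cubic forms*, arXiv:math/0501177.

[Ho] C. Hooley, *On a new technique and its applications to the theory of numbers*, Proc. London Math. Soc. 38 (1979).

[IR] K. Ireland and M. Rosen, *A Classical Introduction to Modern Number Theory*, 2nd ed., Springer, 1990.

[Kak] S. Kakutani, *On equivalence of infinite product measures*, Ann. of Math. 49 (1948).

[Kat] I. Kátai, *A remark on a theorem of H. Daboussi*, Acta Math. Hungar. 47 (1986).

[KS] H. Kim and P. Sarnak, Appendix 2 to H. Kim, *Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$*, J. Amer. Math. Soc. 16 (2003).

[La] B. Landreau, *A new proof of a theorem of van der Corput*, Bull. London Math. Soc. 21 (1989).

[Ma] J. Marklof, *Limit theorems for theta sums*, Duke Math. J. 97 (1999).

[Me] J. Merikoski, *On primes represented by $aX^2+bY^3$*, arXiv:2503.05396.

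[MV] P. Michel and A. Venkatesh, *The subconvexity problem for $GL_2$*, Publ. Math. IHÉS 111 (2010).

[NT] M. Nair and G. Tenenbaum, *Short sums of certain arithmetic functions*, Acta Math. 180 (1998).

[RS] M. Radziwiłł and K. Soundararajan, *Moments and distribution of central $L$-values of quadratic twists of elliptic curves*, Invent. Math. 202 (2015).

[Ro] O. Robert, *Sur le nombre des entiers représentables comme somme de trois puissances*, Acta Arith. 149 (2011).

[Sh] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. Reine Angew. Math. 313 (1980).

[Te] J. Teräväinen, *On the Liouville function at polynomial arguments*, Amer. J. Math. 146 (2024).

[V1] R. C. Vaughan, *A ternary additive problem*, Proc. London Math. Soc. 41 (1980).

[V2] R. C. Vaughan, *On Waring's problem for cubes*, J. Reine Angew. Math. 365 (1986).

[V3] R. C. Vaughan, *The Hardy–Littlewood Method*, 2nd ed., Cambridge University Press, 1997.

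[Ve] A. Venkatesh, *Sparse equidistribution problems, period bounds and subconvexity*, Ann. of Math. 172 (2010).

[Wo] T. D. Wooley, *On Waring's problem: two squares, two cubes and two sixth powers*, Q. J. Math. 65 (2014).
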